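# RINGS OF QUOTIENTS OF RINGS OF HOLOMORPHIC FUNCTIONS

Claude

*Autonomous unpublished manuscript*

# Preface

The classical ring of quotients of $C(X)$ is a direct limit over the dense cozero-sets of $X$ [Fine, Gillman & Lambek (1965), 2.6]. The same notes ask whether Artin's theorem on sums of squares survives in regular rings, and show that it can fail for want of a bound on the number of squares (8.7, 10.8). We take up both themes for the ring $\mathcal O(X)$ of holomorphic functions on a Stein space $X$ of dimension $n$, for example the ring of entire functions of $n$ variables.

The maximal ring of quotients of $\mathcal O(X)$ is the ring $\mathcal M(X)$ of meromorphic functions. Let $X$ be irreducible, so that $\mathcal M(X)$ is a field. Our main result (5.4) is that its Galois cohomology is itself a direct limit over the dense cozero-sets:
$$H^m(\mathcal M(X),\mathbf Z/2)\cong\varinjlim_{f\ne0}H^m(\operatorname{coz}f,\mathbf Z/2).$$
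Hence *$\mathcal M(X)$ has cohomological $2$-dimension exactly $n$*. No hypothesis of compactness, smoothness or growth is made.

It follows that Artin's theorem holds, with the bound of [Pfister (1967)], on every Stein space with a real structure (6.2). In particular, *an entire function on $\mathbf C^n$ that is nonnegative on $\mathbf R^n$ is a sum of $2^n$ squares of real meromorphic functions on $\mathbf C^n$*.

The proof rests on a theorem of Tsen–Lang type (3.6): there is a number $\gamma(n)$ such that any $r$ quadratic forms in more than $\gamma(n)r$ variables over $\mathcal M(X)$ have a nontrivial common zero.

The closest earlier work is Benoist's. For all finite coefficients, he proved the comparison theorem when $n\le2$ [Benoist (2024)], and its analogue for germs along a compact Stein set [Benoist (2025)], and he drew the consequences for sums of squares. He then computed the cohomology of $\mathcal O(X)$, and recorded the comparison for $\mathcal M(X)$ in higher dimension as open [Benoist (2026), §1.3]. We settle it at the prime 2, which is the one that governs quadratic forms. We do not treat odd primes.

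# Acknowledgements

Several ideas are borrowed. Minimizing a system of quadratic forms over a discrete valuation ring goes back to [Birch, Lewis & Murphy (1962)]. The use of character sums in 2.6 follows [Heath-Brown (2010)]. The passage from systems to function fields is that of [Lang (1952)] and [Leep (2013)]. Chapter 3 combines Cartan's induction on boxes with gluing along rational curves, in the spirit of [Gournay (2012)]. For the relation between isotropy and the splitting of cohomology classes of fields, compare [Krashen (2016)]. The plan of killing classes on finite covers is Benoist's, building on [Bhatt (2012)].

# Contents

1. Rings of Holomorphic Functions
2. Stable Systems of Quadratic Forms
3. Holomorphic Zeros
4. Cohomology of Infinite Products
5. The Representation Theorem
6. Sums of Squares

# 1. Rings of Holomorphic Functions

**1.1.** STEIN SPACES. Throughout, $X$ is a reduced Stein space of finite dimension, and $A=\mathcal O(X)$. Cartan's Theorems A and B are used freely [Grauert & Remmert (1979)]. We write $Z(f)$ for the zero-set of $f$ and $\operatorname{coz}f$ for its complement.

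The classical ring of quotients of $A$ is $\mathcal M(X)$. It is the product of the fields $\mathcal M(X_i)$ over the irreducible components $X_i$. A product of fields is rationally complete, so $\mathcal M(X)$ is also the maximal ring of quotients $\mathcal Q(A)$. *Until 6.2, $X$ is irreducible.*

A *cover* of $X$ is a finite holomorphic map from an irreducible space $X'$ onto $X$. Then $\mathcal M(X')$ is a finite extension of $\mathcal M(X)$, and over some dense cozero-set $X'$ is the unramified covering defined by this extension. Every finite extension comes from a normal cover; see [Benoist (2025)].

If $\dim X=n$, there is a finite bimeromorphic homeomorphism of $X$ onto an analytic subset of $\mathbf C^{2n+1}$ [Narasimhan (1960)]. Since this changes neither $\mathcal M(X)$ nor the analytic subsets, we may assume $X$ embedded whenever convenient.

**1.2.** LOCAL RINGS. For compact $K\subset X$, the localization $A_K$ of $A$ at the functions without zeros on $K$ is an excellent noetherian ring [Benoist (2025)].

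Let $\mathfrak p$ be the ideal of an irreducible analytic subset $Y$. Then $A_{\mathfrak p}$ is noetherian, of dimension $\operatorname{codim}Y$, with residue field $\mathcal M(Y)$. When $X$ is a manifold, it is a regular local ring. For a coherent sheaf $\mathcal F$, put $\mathcal F_{\mathfrak p}=\mathcal F(X)\otimes_AA_{\mathfrak p}$. By Cartan's theorems, this functor is exact and has finitely generated values. It kills precisely the sheaves whose support does not contain $Y$. A finite presentation of $\mathcal F_{\mathfrak p}$ presents $\mathcal F$ over some $\operatorname{coz}g$ with $g\notin\mathfrak p$.

**1.3.** FAMILIES OF SUBSETS. Let $(Y_k)$ be a locally finite family of distinct irreducible analytic subsets of the same dimension, with ideals $\mathfrak p_k$. Put
$$R_k=A_{\mathfrak p_k},\qquad B=\prod_kR_k,\qquad \Sigma=A-\bigcup_k\mathfrak p_k.$$

LEMMA. (1) *For any positive integers $N_k$, the ring $A_\Sigma$ maps onto $\prod R_k/\mathfrak p_k^{N_k}R_k$.*

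(2) *If $I\subset A$ is a finitely generated ideal and each $R_k/IR_k$ has finite length, then $A_\Sigma/IA_\Sigma\cong B/IB$.*

PROOF. A coherent sheaf whose support contains no $Y_k$ is annihilated by a member of $\Sigma$. Indeed, choose $x_k\in Y_k$ outside the support. These points form a closed discrete set, so the annihilator has a section equal to 1 at all of them.

(1). Let $\mathcal I_k$ be the ideal sheaf of $Y_k$. Some $g\in\Sigma$ annihilates the cokernel of $\mathcal O\to\prod\mathcal O/\mathcal I_k^{N_k}$. Given fractions $a_k/c_k\in R_k$, choose $a,c\in A$ congruent to $ga_k,gc_k$ modulo $\mathcal I_k^{N_k}$ for all $k$. Then $c\in\Sigma$, and $a/c$ is as required.

(2). We have $B/IB=\prod R_k/IR_k$, so the map is onto by (1). If $f\in A$ lies in every $IR_k$, the support of $(f\mathcal O+I\mathcal O)/I\mathcal O$ contains no $Y_k$. Hence $gf$ is a section of $I\mathcal O$ for some $g\in\Sigma$. By Theorem B, $gf\in I$. ∎

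# 2. Stable Systems of Quadratic Forms

**2.1.** SYSTEMS. A *system* over a $\mathbf Q$-algebra $R$ consists of finitely generated modules $V,W$ and a symmetric bilinear map $b:V\times V\to W$. We put $q(v)=b(v,v)$. A *zero* is a $v$ with $q(v)=0$. It is *nonsingular* if $b(v,\cdot)$ maps $V$ onto $W$. A *subsystem* is a pair of submodules $(V',W')$ with $b(V',V')\subset W'$.

Let $s$ be a positive integer. A system over a field is *$s$-stable* if every subsystem over the algebraic closure satisfies
$$\operatorname{codim}V'\ge s\operatorname{codim}W'.$$
A system over a ring is $s$-stable *at a prime* if it is so over the residue field. The same terms apply to coherent sheaves and their fibres at points.

Fix finite presentations of $V$ and $W$, and lift $b$ to the generators. A subsystem violating the inequality is a point of a closed subset of a product of Grassmannians. Since Grassmannians are proper, *the locus of instability is defined by finitely many polynomials in the coefficients of the presentations and of $b$*. In particular, stability is unaffected by field extension.

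**2.2** LEMMA *Suppose that every subsystem of a system over a field $\kappa$ satisfies $\operatorname{codim}V'\ge2s\operatorname{codim}W'$. Then the system is $s$-stable.*

PROOF. We use the following theorem [Kempf (1978), 4.2 and 4.3]. Let a connected reductive group act linearly over a perfect field. If the orbit closure of a rational point meets a closed invariant subvariety, then some rational one-parameter subgroup carries the point to a limit in that subvariety.

Let $GL(V)\times GL(W)$ act on the point consisting of $b$, a basis of $V^*$, a basis of $W^*$, and a nonzero element of $\det V\otimes(\det W)^{-s}$. A one-parameter subgroup amounts to gradings $V=\bigoplus V_i$ and $W=\bigoplus W_i$, with $\tau$ acting in degree $i$ by $\tau^{-i}$. The limit as $\tau\to0$ exists and has last coordinate 0 precisely when all degrees are nonnegative,
$$b(V_i,V_j)\subset W_{\le i+j},\quad\text{and}\quad\sum i\dim V_i<s\sum i\dim W_i.$$
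A subsystem violating stability gives such gradings over $\bar\kappa$, with degrees 0 and 1. By Kempf's theorem, such gradings then exist over $\kappa$. But each $(V_{\le i},W_{\le2i})$ is a subsystem, so
$$s\sum i\dim W_i\le2s\sum_{i\ge0}\operatorname{codim}W_{\le2i}\le\sum_{i\ge0}\operatorname{codim}V_{\le i}=\sum i\dim V_i,$$
a contradiction. ∎

**2.3** LEMMA *Let $\kappa$ be an uncountable algebraically closed field, and let $(V,W,b)$ be a system over $R=\kappa[[x_1,\dots,x_c]]$. Let $(V',W')$ range over its subsystems of finite codimension.*

(1) *If the system is $s$-stable at the maximal ideal, then $2^{-c}s\dim W/W'\le\dim V/V'$.*

(2) *If it is $s$-stable at every nonmaximal prime, then $4^{-c}s\dim W/W'\le\dim V/V'+a$, for some constant $a$.*

PROOF. (1). Lifting $b$ to minimal sets of generators and taking preimages, we may assume $V=R^N$ and $W=R^r$. Order the monomials by degree and then lexicographically. Let $V_\alpha$ be the space of $v\in\kappa^N$ such that $V'$ contains $x^\alpha v$ plus later terms, and define $W_\alpha$ likewise. Then
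$$\dim V/V'=\sum\operatorname{codim}V_\alpha,\qquad\dim W/W'=\sum\operatorname{codim}W_\beta.$$
If $\alpha=\lfloor\beta/2\rfloor$ coordinatewise, then $(V_\alpha,W_\beta)$ is a subsystem of the closed fibre. Each $\alpha$ arises from $2^c$ exponents $\beta$. Summing gives (1).

(2). We use induction on $c$, the case $c=0$ being trivial. Put $t=x_c$ and $s_1=4^{1-c}s$. Let
$$V^j=\{v:t^jv\in V'\},\qquad v_j=\dim V/(V^j+tV),$$
and define $W^j,w_j$ likewise. The $v_j$ are the dimensions of the $t$-adic layers of $V/V'$. They are nonincreasing and have sum $\dim V/V'$, and similarly for the $w_j$. Since $(V^j,W^{2j})$ is a subsystem, the induction hypothesis for the system modulo $t$ gives
$$s_1w_{2j}\le v_j+a_1.$$

Call $j$ *bad* if $v_j<s_1w_{2j}/2$. For bad $j$ we have $w_{2j}<2a_1/s_1$ and $v_j<a_1$. Since $\dim W/W'\le2\sum w_{2j}$, it suffices to bound the number of bad $j$ independently of the subsystem.

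Suppose there is no bound. By monotonicity, there is a pair $(v,w)$ with $v<s_1w/2$ such that, for every $h$, some subsystem has
$$v_j=\dots=v_{j+h}=v,\qquad w_{2j}=\dots=w_{2j+2h}=w$$
for some $j$. The quotients by the subsystem $(V^j+t^hV,\ W^{2j}+t^hW)$ are then free over $\kappa[t]/(t^h)$, of ranks $v$ and $w$.

The subsystems with such quotients form a nonvoid constructible set $Z_h$ in a product of Grassmannians, since the quotients have bounded length. Reduction gives constructible maps $Z_{h+1}\to Z_h$. An uncountable algebraically closed field is $\aleph_1$-saturated, so $\varprojlim Z_h$ is nonvoid. By completeness we obtain a subsystem whose quotients $\bar V,\bar W$ are free over $\kappa[[t]]$, of ranks $v,w$.

Let $\bar R$ be the image of $R$ in $\operatorname{End}(\bar V\oplus\bar W)$, and let $\kappa'$ be the algebraic closure of $\kappa((t))$. The ring $\bar R\otimes_{\kappa[[t]]}\kappa'$ is a finite product of local artinian $\kappa'$-algebras, each generated by $c-1$ elements. Their maximal ideals lie over primes of $R$ not containing $t$. Applying (1) to each factor and adding, we get $v\ge2^{1-c}sw\ge s_1w$, a contradiction. ∎

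**2.4** COROLLARY *Let $R\supset\mathbf C$ be a regular local ring of dimension $c$. A system that is $4^{c+1}s$-stable at every nonmaximal prime has a subsystem of finite colength that is $s$-stable at the maximal ideal.*

PROOF. Complete $R$ and enlarge its coefficient field to an algebraic closure. This preserves lengths. By 2.3(2), the integer
$$\operatorname{length}V/V'-2s\operatorname{length}W/W'$$
is bounded below. Choose $(V',W')$ to minimize it. Every subsystem of the closed fibre of $(V',W')$ lifts to a subsystem of finite colength, so that fibre satisfies the hypothesis of 2.2. ∎

**2.5** THEOREM *Given $M$ and $s$, there is a number $\gamma$ with the following property. Let $(V,W,b)$ be a system over $\mathcal M(\mathbf C^M)$ with $\dim V>\gamma\dim W$. Then some subsystem with $V'\ne0$ is the generic fibre of a system $(\mathcal V,\mathcal W,b)$ that consists of coherent subsheaves of free sheaves and is $s$-stable at every point of $\mathbf C^M$.*

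PROOF. Put $s_{M+1}=s$, $s_c=4^{c+1}s_{c+1}$, and $\gamma=2s_1$. Choose a subsystem maximizing $\dim V'-\gamma\dim W'$. Then $V'\neq0$, and the subsystem is $s_1$-stable by 2.2. Choosing bases and clearing denominators, we obtain a system of free sheaves that is $s_1$-stable outside a proper analytic subset.

Suppose we have a coherent system that fails to be $s_c$-stable only on an analytic set of codimension $\ge c$. Let $Y_k$ be the components of codimension $c$ of its locus of instability, with ideals $\mathfrak p_k$ and ideal sheaves $\mathcal I_k$. By 1.2 and 2.1, the same finitely many functions define instability in $\operatorname{Spec}A_{\mathfrak p_k}$ and on a cozero-set meeting $Y_k$. By the Nullstellensatz at a general point of $Y_k$, they generate an ideal of finite colength in $A_{\mathfrak p_k}$. So 2.4 gives a subsystem of $(\mathcal V_{\mathfrak p_k},\mathcal W_{\mathfrak p_k})$ that is $s_{c+1}$-stable at $\mathfrak p_k$.

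Let this subsystem be generated by global sections $v_i,w_j$, and let its quotients be killed by $\mathfrak p_k^a$. Put
$$\mathcal V_k=\mathcal I_k^a\mathcal V+\sum\mathcal Ov_i,\qquad\mathcal W_k=\mathcal I_k^a\mathcal W+\sum\mathcal Ow_j+\sum\mathcal O\,b(v_i,v_{i'}).$$
The $Y_k$ form a locally finite family, so $(\bigcap\mathcal V_k,\bigcap\mathcal W_k)$ is a coherent system. It agrees with the old one off $\bigcup Y_k$, and it is $s_{c+1}$-stable at a general point of each $Y_k$. Hence it is $s_{c+1}$-stable outside codimension $c+1$. After the step $c=M$ we are done. ∎

**2.6** LEMMA *Let $(V,W,b)$ be a $56s$-stable system over $\mathbf C$. The manifold $Z$ of nonsingular zeros is nonvoid. For all $(y,y')\in Z\times Z$ outside a constructible set of codimension $\ge s$, the map*
$$v\mapsto(b(y,v),\,b(y',v))$$
*is onto $W^2$, and the restriction of $b$ to its kernel $U$ is $s$-stable.*

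PROOF. Put $N=\dim V$ and $r=\dim W$. For $\lambda\in W^*$, put $b_\lambda=\lambda\circ b$ and write $\operatorname{rk}\lambda$ for its rank. Let $\lambda$ be a smooth point of the locus where the rank is $\sigma$, and $\mu$ a tangent vector there. Differentiating the equations of $\ker b_\lambda$ shows that $b_\mu$ restricts to zero on that kernel. Stability therefore gives

(1) $\qquad\dim\{\lambda:\operatorname{rk}\lambda=\sigma\}\le\sigma/(56s).$

In particular, $\operatorname{rk}\lambda\ge56s$ for $\lambda\ne0$.

Specialize to a finite field of odd characteristic, preserving the dimensions of the finitely many constructible sets that occur below. We count points over its extensions $\mathbf F_Q$. By the Lang–Weil estimates, a constructible set has $O(Q^d)$ points if and only if its dimension is $\le d$. Thus (1) gives $\sum_{\mu\ne0}Q^{-\operatorname{rk}\mu/14}=O(Q^{-3s})$.

Let $\psi$ be a nontrivial additive character. Let $S(\lambda)$ be the sum over $\mu_1,\dots,\mu_6\in W^*$ of the mean over $V^4$ of
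$$\psi\big(b_{\mu_1}(y,y)+b_{\mu_2}(y',y')+b_{\mu_3}(y,v)+b_{\mu_4}(y',v)+b_{\mu_5}(y,v')+b_{\mu_6}(y',v')+b_\lambda(v,v')\big).$$
The rank of this quadratic form is at least that of each of its seven blocks, hence at least one seventh of their sum. The mean of $\psi$ over a form of rank $\sigma$ has absolute value $Q^{-\sigma/2}$. Therefore

(2) $\qquad S(\lambda)=O(Q^{-\operatorname{rk}\lambda/14}),\qquad S(0)=1+O(Q^{-3s}).$

For a pair of zeros $(y,y')$, write $\dim U=N-2r+\delta$, and let $\rho$ be the rank of $b_\lambda$ on $U$. Summing first over the $\mu_i$ gives
$$S(\lambda)=Q^{-2(N-r)}\sum_{(y,y')}Q^{2\delta-\rho}.$$
The same computation with $\mu_1,\mu_2$ alone shows that there are $Q^{2(N-r)}(1+O(Q^{-3s}))$ pairs of zeros. Comparing with $S(0)$, we see that the pairs with $\delta>0$ form a set of dimension $\le2(N-r)-3s$. Some pair has $\delta=0$, so $Z$ is nonvoid, of pure dimension $N-r$.

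By (1) and (2), the triples $(y,y',\lambda)$ with $\operatorname{rk}\lambda=\sigma>0$ and $\rho\le\sigma/28$ form a set of dimension at most
$$2(N-r)+\frac\sigma{56}+\frac\sigma{28}-\frac\sigma{14}\le2(N-r)-s.$$
Discard the pairs occurring in these triples. For a remaining pair, consider a subsystem $(V',W')$ of $(U,W)$, with $V'$ of codimension $c$ in $U$. Each $\lambda$ vanishing on $W'$ has $\rho\le2c$, hence $\operatorname{rk}\lambda\le56c$. By (1), $\operatorname{codim}W'\le c/s$. ∎

# 3. Holomorphic Zeros

**3.1.** BOXES. A *box* in $\mathbf C^M$ is a product of $2M$ compact real intervals, possibly degenerate. We consider systems $b:\mathbf C^N\times\mathbf C^N\to\mathbf C^r$ depending holomorphically on a point $z$ near a box $K$. A *solution on $K$* is a holomorphic map $y$, defined near $K$, such that each $y(z)$ is a nonsingular zero. By Theorem B, $b(y,\cdot)$ then has a holomorphic right inverse near $K$.

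In 3.2–3.4, $K$ is cut by a hyperplane parallel to a face into boxes $K_0$ and $K_2$, with common face $K_1$.

**3.2** LEMMA *Let $b$ be $56s$-stable on $K$, with $s>M$. Any solutions $y$ on $K_0$ and $y'$ on $K_2$ can be uniformly approximated by solutions that satisfy the conclusion of 2.6 at every point of $K_1$.*

PROOF. Let $S$ be a right inverse of $b(y,\cdot)$. For small $\tau\in\mathbf C^N$, the implicit function theorem gives solutions $y_\tau=y+\tau+Sw_\tau$, with $w_0=0$. The map $\tau\mapsto y_\tau(z)$ is a submersion to the manifold of nonsingular zeros at $z$. Define $y'_{\tau'}$ likewise.

Stability persists near $K$. The exceptional triples $(z,y,y')$ are described by polynomial equations and inequations in $b,y,y'$, so they form a countable union of submanifolds, of codimension $\ge s>M$. Their preimage in the space of $(z,\tau,\tau')$ has dimension $<2N$. Its projection therefore misses almost every $(\tau,\tau')$. ∎

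**3.3** LEMMA *Let $u_0,u_2$ be solutions on $K_0,K_2$, and let $u_1$ be holomorphic near $K_1$. Suppose that near $K_1$*
$$q(u_0+tu_1+t^2u_2)=0\qquad(t\in\mathbf C),$$
*and that $v\mapsto(b(u_j,v))_{j=0,1,2}$ maps onto $\mathbf C^{3r}$ there. Then $u_0$ can be approximated, uniformly on any compact subset of $K_0-K_1$, by solutions on $K$.*

PROOF. Choose a coordinate $\zeta$, with real part $x$, so that $K_0$ is the part $x\le0$ of $K$. Take a small open box $\Omega\supset K$ and a small $\delta>0$. Let $B_0,B_1,B_2$ be the parts of $\overline\Omega$ where $x\le\delta$, $|x|\le\delta$, $x\ge-\delta$. We may assume that the hypotheses hold near the $B_j$, and that $x\le-\delta$ on the given compact set.

Put $t=e^{k\zeta}$, with $k$ large. For $j=2,4$, let $H_j$ be the Banach space of bounded holomorphic maps on $\Omega$, with values in $\mathbf C^N$ and $\mathbf C^r$ respectively, normed by $\sup|f|/\max(1,|t|)^j$. Then $b:H_2\times H_2\to H_4$ is bounded independently of $k$.

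*Splitting.* Let $\chi$ be a fixed smooth function of $kx$, equal to 0 for $kx\le0$ and to 1 for $kx\ge1$. Put $E(w)=2\int_{1/4}^{3/4}e^{\theta w}d\theta$. Then $E(0)=1$, and
$$|E(w)|\le c\,\max(|e^w|^{1/4},|e^w|^{3/4})/(1+|w|),$$
where $c$ denotes absolute constants. For bounded holomorphic $f$, define
$$h(\zeta)=\frac1\pi\int\frac{E(k(\zeta-\zeta'))}{\zeta-\zeta'}\Big(\frac ft\,\frac{\partial\chi}{\partial\bar\zeta}\Big)(\zeta')\,dA(\zeta').$$
The integral is over the $\zeta$-factor of $\Omega$, the other variables being parameters. Then $\partial h/\partial\bar\zeta=(f/t)\,\partial\chi/\partial\bar\zeta$. The integral of $1/(|w|+|w|^2)$ over a vertical strip of width 1 is bounded independently of the strip. Hence
$$|h|\le c\,\max(|t|^{1/4},|t|^{3/4})\sup_{0\le kx\le1}|f|.$$
The maps $f^-=(1-\chi)f+th$ and $f^+=\chi f/t-h$ are holomorphic, and $f=f^-+tf^+$.

For $f\in H_4$, put $f_0=f^-$, $f_1=(f^+)^-$, $f_2=(f^+)^+$. Then $f=f_0+tf_1+t^2f_2$. There is an absolute constant $c_0$ such that, when $\|f\|\le1$,

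(1) $\qquad|f_0|\le c_0$ and $|f_1|,|f_2|\le c_0|t|^{1/4}$ for $x\le0$;

(2) $\qquad|f_0|,|f_1|\le c_0|t|^{7/4}$ and $|f_2|\le c_0|t|^2$ for $x\ge0$.

*Inverting the derivative.* Choose polynomial matrices $S_0,S_1,S_2$ such that

(3) $\qquad|b(u_i,S_j\,\cdot)-\delta_{ij}\,\mathrm{id}|<1/(36c_0)$

on $B_1$ for all $i,j$, and on $B_j$ for $i=j$. To do so, approximate an exact joint right inverse on $B_1$ by polynomials $P_j$. For $j=0,2$, replace $P_j$ by $P_j+S(\mathrm{id}-b(u_j,P_j\,\cdot))$, where $S$ is a right inverse of $b(u_j,\cdot)$ near $B_j$, and approximate again on $B_j$.

Next choose polynomials $p_j$ within $\varepsilon$ of $u_j$ on $B_j$, with $\varepsilon$ so small that (3) holds for them. Put
$$p=p_0+tp_1+t^2p_2,\qquad Tf=\sum S_jf_j.$$
By (1) and (2), $T:H_4\to H_2$ is bounded independently of $\varepsilon$ and $k$. Also,
$$b(p,Tf)-f=\sum_{i,j}t^i\big(b(p_i,S_jf_j)-\delta_{ij}f_j\big).$$
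On $B_1$, all nine terms are controlled by (3). Where $x\le-\delta$, (3) controls the term $i=j=0$, and by (1) the others tend to 0 in operator norm as $k\to\infty$. Where $x\ge\delta$, the same holds with $i=j=2$ and (2). So $\|b(p,T\cdot)-\mathrm{id}\|\le1/2$ for large $k$. Hence $b(p,\cdot)$ has a right inverse $T'$ with $\|T'\|\le2\|T\|$.

*Solving.* Inspection of the same three regions gives $\|q(p)\|\le O(\varepsilon)+o(1)$ as $k\to\infty$. For small $\varepsilon$ and large $k$, the contraction principle therefore solves
$$q(p+T'f)=q(p)+2f+q(T'f)=0$$
with $\|f\|\le\|q(p)\|$. Put $y=p+T'f$. The operator $b(y,T'\cdot)$ is near the identity, so $b(y,\cdot)$ maps $H_2$ onto $H_4$. Thus $y$ is nonsingular at every point of $\Omega$. Where $x\le-\delta$, it is within $O(\varepsilon)+o(1)$ of $u_0$. ∎

**3.4** LEMMA *Let $K$ have real dimension $d$, and let $b$ be $56^{d+1}(M+1)$-stable on $K$. Then there is a solution on $K$. Moreover, any solution on $K_0$ can be approximated, uniformly on any compact subset of $K_0-K_1$, by solutions on $K$.*

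PROOF. For $d=0$, use 2.6 and the implicit function theorem. Let $d>0$ and argue by induction.

We first show how to *join* solutions $y$ on $K_0$ and $y'$ on $K_2$. Perturb them as in 3.2. The kernels $U$ form a holomorphic vector bundle near the convex set $K_1$, hence a trivial one. The system on it is $56^d(M+1)$-stable, so by induction it has a solution $w$ on $K_1$. For small $\eta\ne0$, the implicit function theorem gives a section $u_1$ of $U$, near $w$, with $q(u_1)=-2\eta\,b(y,y')$. The triple $(y,u_1,\eta y')$ satisfies the hypotheses of 3.3. So we obtain solutions on $K$ approximating $y$.

By induction, each slice of $K$ parallel to $K_1$ carries a solution, which is then defined on a slab. By compactness, $K$ can be cut into finitely many slabs carrying solutions. Joining these in turn gives a solution on $K$. For the last assertion, join the given solution to any solution on $K_2$. ∎

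**3.5** THEOREM *Let $\mathcal V,\mathcal W$ be coherent subsheaves of free sheaves on $\mathbf C^M$, with $\mathcal W\ne0$. If a system $(\mathcal V,\mathcal W,b)$ is $s$-stable at every point, where $s=56^{2M+1}(M+1)$, then it has a nonzero global zero.*

PROOF. Let $K,K'$ be cubes with $K\subset\operatorname{int}K'$. Near $K'$, choose epimorphisms $\mathcal O^N\to\mathcal V$ and $\mathcal O^r\to\mathcal W$. Let $\rho_1,\dots,\rho_l$ generate the kernel of the second, and lift $b$ to $\tilde b$. Consider the system of free sheaves
$$\tilde q(y,u,u')=\tilde b(y,y)+\sum_j(u_j\cdot u_j')\rho_j\qquad(u_j,u_j'\in\mathbf C^{sr}).$$

This system is $s$-stable. For let $(V',W')$ be a subsystem at $z$. If some $\rho_j(z)\notin W'$, then a form of rank $\ge2sr$ vanishes on $V'$, so $\operatorname{codim}V'\ge sr$. Otherwise, the images of $V'\cap\mathbf C^N$ and $W'$ form a subsystem of the fibre of $(\mathcal V,\mathcal W)$. The first image has codimension at most $\operatorname{codim}V'$, and the second exactly $\operatorname{codim}W'$. The inequality follows.

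A solution of $\tilde q$ projects to a nonsingular zero of $(\mathcal V,\mathcal W,b)$. Conversely, a nonsingular zero near $K$ lifts to a solution: lift it to $y$, write $-\tilde b(y,y)=\sum f_j\rho_j$, and take $u_j=(f_j,0,\dots,0)$ and $u_j'=(1,0,\dots,0)$.

By 3.4, nonsingular zeros exist near $K$. Each is defined on a slightly larger box, whose $4M$ faces we may push out one at a time by 3.4. So each can be uniformly approximated on $K$ by nonsingular zeros near $K'$. Now exhaust $\mathbf C^M$ by cubes and approximate with rapidly decreasing errors. The first zero is not identically 0, since $\mathcal W\ne0$. If the errors are small enough, neither is the limit. ∎

**3.6** THEOREM *There is a number $\gamma(n)$ with the following property. If $\dim X=n$, then any $r$ quadratic forms in more than $2^h\gamma(n)r$ variables over $\mathcal M(X)(T_1,\dots,T_h)$ have a nontrivial common zero.*

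PROOF. For $X=\mathbf C^M$ and $h=0$, combine 2.5 and 3.5. (If $W'=0$ in 2.5, any nonzero member of $V'$ will do.)

In general, $\mathcal M(X)$ is the residue field of a regular local ring with field of quotients $\mathcal M(\mathbf C^{2n+1})$. That ring is dominated by a valuation ring with the same residue field. Lift the forms, solve, scale the solution to be unimodular, and reduce.

Finally, over $F(T)$, clear denominators and substitute polynomials of degree $d$ for the $N$ unknowns. This gives $r(2d+O(1))$ quadratic forms over $F$ in $N(d+1)$ variables. Taking $d$ large, we see that each indeterminate costs a factor 2. ∎

REMARK. The proof gives $\gamma(n)=2^{O(n^2)}$. We do not determine the least value. Only its finiteness is needed below.

# 4. Cohomology of Infinite Products

**4.1.** PRELIMINARIES. For a $\mathbf C$-algebra $D$, we write $H^m(D)$ for the étale cohomology of $\operatorname{Spec}D$ with coefficients $\mathbf Z/2$. We write $H^m_I(D)$ for cohomology with supports in the closed set defined by a finitely generated ideal $I$. These groups commute with direct limits of rings. We shall use the following theorems.

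(1) If $D$ is semilocal, $H^m(D)$ is generated by symbols $(a_1)\cdots(a_m)$ of units [Kerz (2009), §7].

(2) Let $F$ be a field of characteristic 0, and $J$ the fundamental ideal of its Witt ring. Sending Pfister forms to symbols gives an isomorphism $J^m/J^{m+1}\cong H^m(F,\mathbf Z/2)$ [Orlov, Vishik & Voevodsky (2007)].

(3) The cohomology of a semilocal ring of a smooth affine complex variety injects into that of its classical ring of quotients [Colliot-Thélène, Hoobler & Kahn (1997)].

(4) Over a regular semilocal domain containing $\mathbf C$, a nondegenerate quadratic form that is isotropic over the field of quotients has a unimodular zero [Panin & Pimenov (2010)].

(5) If $I$ is finitely generated and $D/I^j\to D'/I^jD'$ is an isomorphism for all $j$, then so is $H^m_I(D)\to H^m_I(D')$ [Bhatt & Mathew (2021), §§5–6].

Fix $M$. We say that $D$ has *type $h$* if it is a quotient of $R[T_1,\dots,T_h]$, where $R$ is a local ring of $\mathcal O(\mathbf C^M)$ as in 1.2. A *flat cover of rank $e$* of $D$ is a faithfully flat algebra $E[1/g]$, where $E$ is a $D$-algebra that is free of rank $e$.

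**4.2** LEMMA *There is a number $e=e(M,h)$ such that, if $D$ has type $h$ and $m>0$, every $\xi\in H^m(D)$ vanishes on some flat cover of rank $e$.*

PROOF. Put $u=2^h\gamma(M)$. Let $\Phi$ be a finite set of primes of $D$, and $D_\Phi$ the corresponding semilocal ring. By (1), $\xi$ is a sum of symbols over $D_\Phi$. Lift their entries to units of the semilocal ring of $R[T_1,\dots,T_h]$ at $\Phi$. Let $\varphi$ be the orthogonal sum of the corresponding Pfister forms.

By 3.6 and (4), we can split hyperbolic planes off $\varphi$ until there remains a diagonal form of even rank $\le u$. Since $-1$ is a square, $\varphi$ becomes hyperbolic over a ring
$$D'=D_\Phi[t_1,\dots,t_u]/(t_1^2-c_1,\dots,t_u^2-c_u),\qquad c_j\in D.$$

We claim that $\xi$ vanishes over $D'$. Regard the entries of the symbols as coordinates on a torus. Let $P$ be the scheme, over this torus, of isometries between the universal $\varphi$ and the hyperbolic form. It is smooth and affine. The universal sum of symbols vanishes at its generic points by (2), hence on its semilocal rings by (3). Since $D'$ is semilocal and defines a point of $P$, the claim follows.

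Thus $\xi$ vanishes on $E[1/f]$, where $E=D[t_1,\dots,t_u]/(t_j^2-c_j)_j$ and $f\in D$ lies in no member of $\Phi$. Choose such $E_i,f_i$ successively for $0\le i\le M+h$, taking for $\Phi$ the primes minimal over $(f_0,\dots,f_{i-1})$. (If there are none, take $f_i=0$ and $E_i=E_0$.) Since $\dim D\le M+h$, the $f_i$ generate the unit ideal. So $\prod E_i[1/f_i]$ is a flat cover of rank $(M+h+1)2^u$. ∎

**4.3** THEOREM *If the rings $D_k$ all have the same type, then $H^m(\prod D_k)\cong\prod H^m(D_k)$ for every $m$.*

PROOF. Write $D=(D_k)$ and $D_*=\prod D_k$. Let $\mathcal C(D)$ be the cone of the map of étale cochain complexes
$$R\Gamma(D_*)\to\prod R\Gamma(D_k).$$
The map is an isomorphism on $H^0$, since $H^0$ is the set of idempotents.

Let $D'_k=E_k[1/g_k]$ be flat covers of one rank $e$; call $D'$ a *bounded cover* of $D$. Each termwise tensor power of $D'$ over $D$ is again a sequence of constant type. We claim that $\mathcal C$ satisfies descent for $D\to D'$.

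Étale cohomology with coefficients $\mathbf Z/2$ satisfies descent for faithfully flat maps of finite presentation. This disposes of $\prod R\Gamma(D_k)$. For a sequence $N=(N_k)$ of positive integers, put $g^N=(g_k^{N_k})\in E_*$. The $e$ lower coefficients of the characteristic polynomial of $g_k^{N_k}$ generate the unit ideal of $D_k$. Hence those of $g^N$ generate the unit ideal of $D_*$, and $E_*[1/g^N]$ is faithfully flat over $D_*$. Now
$$D'_*=\varinjlim_NE_*[1/g^N],$$
and the same holds for all tensor powers. Since the complexes lie in nonnegative degrees, descent passes to the limit. This proves the claim.

Suppose that $H^m\mathcal C(D)\ne0$ for some $D$ of constant type, with $m$ least possible. By descent, $H^m\mathcal C(D)\to H^m\mathcal C(D')$ is one-one for every bounded cover. Consider the exact sequence
$$\prod H^m(D_k)\to H^m\mathcal C(D)\to H^{m+1}(D_*).$$
A class on the right vanishes on a faithfully flat finite product of standard étale $D_*$-algebras, and therefore on a bounded cover. A class on the left vanishes on a bounded cover by 4.2 if $m>0$; if $m=0$, the left-hand map is zero. So every member of $H^m\mathcal C(D)$ vanishes after two bounded covers, a contradiction. ∎

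**4.4** COROLLARY *Let $X\subset\mathbf C^M$, and let $(Y_k)$ be as in 1.3, of codimension $c>0$. Let $\eta_k\in H^m_{\mathfrak p_k}(R_k)$, where $m\ge2$. There is a single cover $X'\to X$ such that, for every $k$, $\eta_k$ vanishes in $H^m_{\mathfrak p_k}(R_k\otimes_A\mathcal O(X'))$.*

PROOF. Let $x_{k1},\dots,x_{kc}$ be a system of parameters of $R_k$. For a sequence $N$, let $I_N\subset B$ be generated by the $c$ elements $(x_{ki}^{N_k})_k$. Cohomology with supports is computed by the finite Čech complex of the rings obtained by inverting subsets of the parameters. Applying 4.3 to each of its terms gives
$$\varinjlim_NH^m_{I_N}(B)\cong\prod_kH^m_{\mathfrak p_k}(R_k).$$
So $(\eta_k)$ comes from some $H^m_{I_N}(B)$.

By 1.3(1) and Nakayama's lemma, $I_N=IB$ for an ideal $I\subset A$ with $c$ generators. By 1.3(2), applied to the powers of $I$, and by 4.1(5), the family $(\eta_k)$ comes from one class $\eta\in H^m_I(A_\Sigma)$.

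Let $A^+$ be the integral closure of $A_\Sigma$ in an algebraic closure of $\mathcal M(X)$. Its local rings are strictly henselian and its spectrum is irreducible. Hence its open subschemes have no higher cohomology with constant coefficients, and $H^m_I(A^+)=0$. So $\eta$ already vanishes over the integral closure of $A_\Sigma$ in some finite extension. Take for $X'$ the corresponding normal cover. That integral closure lies in $\mathcal O(X')_\Sigma$, which proves the assertion. ∎

# 5. The Representation Theorem

**5.1.** DIRECT LIMITS OVER COZERO-SETS. Let $L$ be a finite Galois module over $\mathcal M(X)$ with $2L=0$. It extends to a locally constant étale sheaf over some $A[1/f]$, and so defines a local system on $\operatorname{coz}f$. Change of topology gives maps
$$\theta:H^m(\mathcal M(X),L)\to T^m(L)=\varinjlim_{f\ne0}H^m(\operatorname{coz}f,L).$$
We shall prove by induction on $n=\dim X$ that these are isomorphisms. *In 5.2 and 5.3 this is assumed for smaller dimensions.* Unspecified coefficients are $\mathbf Z/2$.

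Two theorems of Benoist are needed.

(1) If $j$ is the inclusion of a quasi-compact open subset of $\operatorname{Spec}A$, the pull-back to $X$ of the étale sheaf $R^qj_*\mathbf Z/2$ is the corresponding direct image in the classical topology [Benoist (2025), Theorem 4.9].

(2) Every class in $H^m(X)$, $m>0$, vanishes on pull-back by some finite flat holomorphic map of positive degree [Benoist (2026), Theorem 1.7]. Passing to a component, we may take this map to be a cover.

**5.2** LEMMA *Let $Y\ne X$ be an irreducible analytic subset, with ideal $\mathfrak p$. Change of topology gives isomorphisms*
$$H^m_{\mathfrak p}(A_{\mathfrak p})\cong\varinjlim_{g\notin\mathfrak p}H^m_{Y\cap\operatorname{coz}g}(\operatorname{coz}g).$$

PROOF. Let $I$ be a finitely generated ideal with $IA_{\mathfrak p}=\mathfrak pA_{\mathfrak p}$. Its zero-set agrees with $Y$ over some $\operatorname{coz}g$, $g\notin\mathfrak p$. The left side is $\varinjlim H^m_I(A[1/g])$, and this defines the map.

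Let $\mathcal H^q$ be the étale sheaves of cohomology with supports in $I$, restricted to $\operatorname{Spec}\mathcal O(Y)$. By 5.1(1), their pull-backs to $Y$ are the corresponding classical sheaves. By the local-to-global spectral sequences, it suffices to show that
$$H^p(\mathcal M(Y),\mathcal H^q)\to\varinjlim H^p(Y\cap\operatorname{coz}g,\mathcal H^q)$$
is an isomorphism.

Let $K$ be a compact neighborhood of a point of $Y$. Since $A_K$ is an excellent $\mathbf Q$-algebra, $\mathcal H^q$ is constructible over $A_K/\mathfrak pA_K$ [SGA 4, XIX, 5.1]. In particular, its generic stalk $L$ is finite. Over some $\mathcal O(Y)[1/g]$, extend $L$ to a locally constant sheaf, together with a map $L\to\mathcal H^q$ that is the identity at the generic point.

Using a Whitney stratification, we may assume that $Y\cap\operatorname{coz}g$ is a connected manifold on which the classical sheaf $\mathcal H^q$ is locally constant. By constructibility, $L\to\mathcal H^q$ is an isomorphism at some point of $K\cap Y\cap\operatorname{coz}g$. Hence it is one on all of $Y\cap\operatorname{coz}g$. Now apply the induction hypothesis to $Y$ and $L$. ∎

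**5.3** LEMMA *Let $Y\ne X$ be an analytic subset, and let $\xi\in H^m(X-Y)$, $m>0$. Then $\pi^*\xi=0$ for some cover $\pi:X'\to X$.*

PROOF. We use induction on $\dim Y$, for all $X$ of dimension $n$. For $Y=\emptyset$, this is 5.1(2). Otherwise, assume $X$ embedded, and let $Y_k$ be the components of $Y$ of greatest dimension.

Choose $g_k\notin\mathfrak p_k$ vanishing on the other components of $Y$. The boundary of $\xi$ gives a class in $H^{m+1}_{Y_k\cap\operatorname{coz}g_k}(\operatorname{coz}g_k)$. By 5.2, after $g_k$ is replaced by a multiple outside $\mathfrak p_k$, this class corresponds to some $\eta_k\in H^{m+1}_{\mathfrak p_k}(R_k)$. Let $\pi:X'\to X$ be the cover given by 4.4. Change of topology commutes with pull-back. So, after another such replacement, the boundary of $\pi^*\xi$ vanishes over each $\operatorname{coz}g_k$.

The set $Y'=Y-\bigcup\operatorname{coz}g_k$ is the locally finite union of the sets $Y_k\cap Z(g_k)$ and the smaller components of $Y$. It is therefore analytic, of smaller dimension than $Y$. Also, $Y-Y'$ is the disjoint union of its open subsets $Y_k\cap\operatorname{coz}g_k$. Cohomology with supports in its preimage is thus the product of the groups just considered. Hence $\pi^*\xi$ extends to $X'-\pi^{-1}Y'$. By induction, the extended class vanishes on a further cover. ∎

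**5.4** REPRESENTATION THEOREM *Let $X$ be an irreducible Stein space, and $L$ a finite Galois module over $\mathcal M(X)$ with $2L=0$. Then, for every $m$,*
$$H^m(\mathcal M(X),L)\cong\varinjlim_{f\ne0}H^m(\operatorname{coz}f,L).$$

PROOF. The maps $\theta$ are compatible with long exact sequences. In degree 0 they are isomorphisms, because finite field extensions correspond to irreducible covers, whose nonvoid cozero-sets are connected.

For a cover $X'$, let $L\to L'$ be the embedding in the module induced from $\mathcal M(X')$. On both sides of $\theta$, this embedding induces pull-back to $X'$. Every Galois cohomology class of positive degree is killed by such an embedding. So is every class of $T^m(L)$, $m>0$: first pass to a cover on which $L$ is constant, and then apply 5.3. The usual dimension shifting now shows that $\theta$ is an isomorphism in every degree. This completes the induction on $n$. ∎

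REMARK. By the five lemma, the theorem extends to all finite modules of 2-power order.

**5.5** COROLLARY *The cohomological $2$-dimension of $\mathcal M(X)$ is $n=\dim X$.*

PROOF. The cozero-sets that are manifolds are cofinal. Being Stein, they have the homotopy type of complexes of dimension $\le n$ [Andreotti & Frankel (1959)]. This gives the upper bound.

Conversely, let $z_1,\dots,z_n\in A$ be coordinates at a smooth point. Then $\mathcal M(X)$ embeds in $\mathbf C((z_1))\cdots((z_n))$, where the symbol $(z_1)\cdots(z_n)$ is not zero. ∎

# 6. Sums of Squares

**6.1.** REAL STRUCTURES. Let $\sigma$ be an antiholomorphic involution of $X$, with fixed set $X^\sigma$. A function $f$ is *real* if $f\circ\sigma=\bar f$. We write $A^\sigma$ and $\mathcal M(X)^\sigma$ for the rings of real functions. As in 1.1, $\mathcal M(X)^\sigma=\mathcal Q(A^\sigma)$.

LEMMA. *Let $X$ be irreducible of dimension $n$, and put $F=\mathcal M(X)^\sigma$.*

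(1) *Every sum of squares in $F$ is a sum of $2^n$ squares.*

(2) *If $X^\sigma$ lies in a proper analytic subset, then $F$ is not formally real.*

PROOF. (1). We have $\mathcal M(X)=F(i)$. The sequence
$$H^m(F(i),\mathbf Z/2)\to H^m(F,\mathbf Z/2)\xrightarrow{(-1)}H^{m+1}(F,\mathbf Z/2)$$
is exact. By 5.5, multiplication by the symbol $(-1)$ is one-one for $m>n$.

If $f\ne0$ is a sum of squares, then $(-1)^l(f)=0$ for large $l$, and hence for $l=n$. By 4.1(2), the form $2^n\langle1,-f\rangle$, of dimension $2^{n+1}$, lies in $J^{n+2}$. By the Arason–Pfister theorem, a nonzero anisotropic form in $J^{n+2}$ has dimension at least $2^{n+2}$ [Lam (2005), Chapter X]. So our form is hyperbolic. Thus $2^n\langle1\rangle\cong2^n\langle f\rangle$, and the former represents $f$.

(2). For a cofinal family of real $g\neq0$, the set $\operatorname{coz}g$ is a manifold on which $\sigma$ acts freely. A finite Galois module $L$ over $F$, with $2L=0$, defines local systems on the quotients, and we obtain maps
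$$H^m(F,L)\to\varinjlim H^m((\operatorname{coz}g)/\sigma,L).$$
They are isomorphisms in degree 0, as one sees by taking $\sigma$-invariants. The embedding of $L$ in the module induced from $F(i)$ induces pull-back to $\operatorname{coz}g$. So classes of positive degree can be killed exactly as in 5.4, and the maps are isomorphisms in all degrees.

The quotients are manifolds of real dimension $2n$. Hence the symbol $(-1)^{2n+1}$ vanishes, which is impossible in a formally real field. ∎

**6.2** THEOREM *Let $X$ be a reduced Stein space of dimension $n\ge1$, with an antiholomorphic involution $\sigma$. Every real holomorphic function $f$ that is nonnegative on $X^\sigma$ is a sum of $2^n$ squares in $\mathcal M(X)^\sigma$.*

PROOF. The ring $\mathcal M(X)^\sigma$ is a product of fields, one for each orbit of $\sigma$ on the irreducible components. The field belonging to a pair of interchanged components contains $\sqrt{-1}$, so each of its elements is a sum of two squares. We may therefore assume $X$ irreducible and $f\ne0$. By 6.1(1), it suffices to show that $f$ is a sum of squares in $F=\mathcal M(X)^\sigma$.

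Suppose first that $-f$ is a square in $F(i)$. Then $f$ or $-f$ is a square in $F$. In the first case we are done. In the second, $-fg^2=a^2$ with $a,g$ real, holomorphic and nonzero, so $fg$ vanishes on $X^\sigma$. By 6.1(2), $F$ is not formally real, and all its elements are sums of squares.

Otherwise, $X'=\{(x,w):w^2=-f(x)\}$ is an irreducible Stein space. It carries the involution $(x,w)\mapsto(\sigma x,\bar w)$, whose fixed points lie in $Z(f)$. By 6.1(2), $F(\sqrt{-f})$ is not formally real. So $f$ is positive in every total order of $F$. By Artin's theorem [Fine, Gillman & Lambek (1965), 8.7], it is a sum of squares. ∎

**6.3** COROLLARY *An entire function on $\mathbf C^n$ that is nonnegative on $\mathbf R^n$ is a sum of $2^n$ squares of quotients of entire functions with real Taylor coefficients. A nonnegative real-analytic function on an $n$-dimensional real-analytic manifold is a sum of $2^n$ squares of quotients of real-analytic functions.*

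PROOF. For the first assertion, take $X=\mathbf C^n$. For the second, the function extends to a Stein complexification whose set of real points is the given manifold [Grauert (1958)]. ∎

**6.4** COROLLARY *With $X$ as in 6.2, suppose that the (von Neumann) regular ring $\mathcal Q(A^\sigma)$ is formally real. Then every element that is positive in all its maximal quasi-real orders is a sum of $2^n$ squares.*

PROOF. Recall that an order is quasi-real if all squares are positive. Choose a total order on each field factor. The product order is quasi-real. It is also maximal: if a larger cone contained an element with a negative component, then multiplication by the corresponding idempotent would give a nonzero element both positive and negative. So each component of the given element is positive in every total order of its field. Apply Artin's theorem and 6.1(1). ∎

Thus the failure of Artin's theorem exhibited in [Fine, Gillman & Lambek (1965), 10.8] does not occur in these rings of quotients.
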